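\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\proofstep}[2]{\par\addvspace{\medskipamount}\noindent\emph{Step #1: #2.}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
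\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Discrete Embeddings of All 3-Manifold Groups in a Single Lie Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is an integer $N$ such that the fundamental group of every compact 3-manifold is isomorphic to a discrete subgroup of $\SL(N,\R)$ with entries in a number field. The statement concerns the group itself, and not only a subgroup of finite index. In particular, every compact aspherical 3-manifold, whether or not it is nonpositively curved, is homotopy equivalent to a quotient of one fixed nonpositively curved symmetric space.
\end{abstract}

\maketitle

\section{Introduction}

Let $\SL^\pm(N,\R)$ be the group of real $N\times N$ matrices of determinant $\pm1$. We say that a group belongs to the class $\DD(N)$ if it is isomorphic to a discrete subgroup of $\SL^\pm(N,\R)$ all of whose entries are algebraic numbers. This class is closed under taking subgroups. If a group has a subgroup of index $k$ in $\DD(N)$, then the induced representation places it in $\DD(kN)$.

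The holonomy representation shows that every closed hyperbolic 3-manifold group lies in $\DD(4)$. The following example shows what goes wrong once the manifold contains a torus.

\begin{remark}\label{shapes}
Glue two one-cusped hyperbolic 3-manifolds along their boundary tori, and let $T\cong\Z^2$ be the fundamental group of the common torus. The logarithm of each holonomy extends to a linear map on $T\otimes\C$, and the kernel of this map is a line recording the shape of the cusp. The two lines are in general different, and then no nontrivial symmetric powers of the two holonomies agree on $T$. The customary remedy is to pass to a finite cover, but the degree of the cover depends on the manifold.

Even when two representations do agree on $T$, the resulting representation of the amalgam need not be faithful. The customary remedy here is to deform it by a transcendental parameter \cite{Shalen}, which gives no control over discreteness.
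\end{remark}

Thurston asked whether every finitely generated 3-manifold group embeds in $\GL(4,\R)$, and Button \cite{Button} showed that some graph manifold groups do not. Whether a larger dimension works for all 3-manifolds is asked in \cite{AFW} and in \cite[Problem~3.37(b)]{K3}. The fundamental groups of closed nonpositively curved 3-manifolds are virtually special \cite{Agol,Liu,PW}, so each lies in some $\GL(n,\Z)$, with $n$ depending on the manifold. For the remaining graph manifolds, Douba \cite{DoubaVU,DoubaCAT} showed that a faithful representation must have nontrivial unipotent matrices in its image. Faithful representations of these groups were recently constructed by Wise \cite{Wise} and by Wu--Ye \cite{WuYe}; both constructions use a finite cover of uncontrolled degree and transcendental parameters. Uniform bounds on the dimension for Seifert manifolds and for graph manifolds are the subject of the preprints \cite{SeifertUniform,GraphUniform}, which we do not use.

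We overcome both difficulties in Remark \ref{shapes}, for all 3-manifolds.

\begin{theorem}\label{main}
There is an integer $N$ such that the fundamental group of every compact connected 3-manifold is isomorphic to a discrete subgroup of $\SL(N,\R)$ whose entries lie in a number field.
\end{theorem}

The proof has two main ingredients. The first is a representation of a cusped hyperbolic 3-manifold group, built from symmetric powers of the holonomy by nonsplit extensions, whose restriction to each cusp can be adjusted to agree with that of a neighbor of any shape. The second is a way of bending a representation along the edges of a tree which keeps certain inner products nonnegative, so that no cancellation occurs. It needs no estimates on the vertex groups, and this is what lets us use representations that are far from semisimple.

\begin{corollary}\label{cor}
Let $N$ be as in Theorem \ref{main}.
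\begin{enumerate}[label=(\roman*)]
\item Every compact aspherical 3-manifold is homotopy equivalent to a complete Riemannian manifold locally isometric to $\SL(N,\R)/\mathrm{SO}(N)$.
\item The fundamental group of every connected 3-manifold, compact or not, embeds in $\GL(N,\C)$.
\end{enumerate}
\end{corollary}

Statement (i) holds because the group in question is torsion-free. For (ii), every finitely generated subgroup is the fundamental group of a compact 3-manifold by Scott's core theorem \cite{Scott}. By Mal'cev's local theorem \cite[Chapter~2]{Wehrfritz}, the whole group is then linear of degree $N$ over a field of characteristic zero. The group is countable, so the field may be taken inside $\C$.

\begin{remark}
Our proof shows that $N=10^{42}$ suffices, and we have not tried to make $N$ small. Lens spaces show that the degree of the number field cannot be bounded. Our representations send JSJ tori to unipotent matrices up to finite index; by Douba's theorem, unipotents cannot be avoided in general.
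\end{remark}

\begin{remark}
Bending along an edge group goes back to Shalen \cite{Shalen} and Johnson--Millson \cite{JM}. Unipotent bending with an indeterminate parameter is used to prove faithfulness in \cite{DT,Wise}. Wise absorbs the Euler number of a Seifert block into a Heisenberg group, and our treatment of Seifert blocks elaborates on that device, with parabolic cohomology in place of a handle of the base. Lemma \ref{free} is in the spirit of the combination theorems of Danciger--Gu\'eritaud--Kassel \cite{DGK}.
\end{remark}

\subsection*{Organization}
Section \ref{prelim} sets up notation, states the cohomological theorem we need, and proves some lemmas. Section \ref{proof} contains the proof of Theorem \ref{main}, in three parts: the hyperbolic blocks (Theorem \ref{hyp}), the Seifert blocks (Theorem \ref{seif}), and the bending (Theorem \ref{bend}).

\section{Preliminaries}\label{prelim}

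\subsection{Definitions}

We use geometrization and the JSJ decomposition freely; see \cite{AFW}. Representations are finite-dimensional, and complex unless stated otherwise.

Let $\mathfrak M$ be the class of connected closed oriented 3-manifolds cut along a nonempty family of disjoint incompressible tori into \emph{blocks}, subject to two conditions. First, each block is either \emph{hyperbolic}, meaning that its interior has a complete hyperbolic metric of finite volume, or \emph{Seifert}, meaning that it fibers over an orientable orbifold of negative Euler characteristic. Second, if both sides of a torus are Seifert, then the two fibers are not parallel.

Let $v$ be a block with fundamental group $G_v$. We fix homomorphisms
\[
h_v:G_v\to\PSL(2,\Qb),\qquad \psi_v:G_v\to\mathbb Q .
\]
If $v$ is hyperbolic, $h_v$ is the holonomy compatible with the orientation, which is algebraic by rigidity, and $\psi_v$ is nonzero on every peripheral subgroup. Such a $\psi_v$ exists because, by Poincar\'e duality, no boundary torus has trivial image in rational first homology. If $v$ is Seifert with fiber $f_v$, then $h_v$ is the holonomy of a complete hyperbolic structure of finite area on the base with algebraic entries (such structures are dense in Teichm\"uller space), and $\psi_v(f_v)=1$. For even $k$, we write $\Sym^k h_v$ for the composite of $h_v$ with the irreducible representation of dimension $k+1$.

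For a boundary torus $e$ of $v$, let $T_e<G_v$ be its group and let $\ft_e=T_e\otimes\C$. The logarithm of $h_v$ extends to a linear map $\ft_e\to\mathfrak{sl}(2,\C)$ of rank one. Let $X_e$ be the vector in its kernel with $\psi_v(X_e)=1$. If $v$ is Seifert, then $X_e=f_v$. If $v$ is hyperbolic, the kernel is a nonreal line, so $\psi_v$ does not vanish on it.

Write $\bar e$ for the same torus seen from its other side. If both sides are hyperbolic, they induce opposite orientations on the torus, so $X_e$ and $X_{\bar e}$ lie in opposite components of the complement of the real circle in $\mathbb P(\ft_e)$. In all cases, $X_e$ and $X_{\bar e}$ are linearly independent.

Let $T\cong\Z^2$ and $\ft=T\otimes\C$. Let $\OO=\bigoplus\OO_m$ be the symmetric algebra of $\ft$, and $\mm$ the ideal generated by $\ft$. By taking logarithms, we identify unipotent representations of $T$ with $\OO$-modules on which $\mm$ is nilpotent, and we call these simply \emph{modules}.

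We describe modules by Macaulay's inverse systems. A \emph{functional} is a linear map $F:\OO\to\C$ vanishing in large degrees, and $F_m$ denotes its component in $\OO_m^*$. The ring $\OO$ acts by $(pF)(q)=F(pq)$, and we set $E(F)=\OO F$. If $u\in\OO$ has nonzero constant term, then $E(uF)=E(F)$. If $\Phi$ is the top nonzero component of $F$, then comparing top components gives
\begin{equation}\label{top}
\dim E(F)\geq\dim E(\Phi).
\end{equation}
We call $\Phi\in\OO_{2n}^*$ \emph{nondegenerate} if the bilinear form $\Phi(pq)$ on $\OO_n$ is nondegenerate. In that case no nonzero element of degree at most $n$ annihilates $\Phi$, and $\dim E(\Phi)=(n+1)^2$. Given a basis $X,Y$ of $\ft$, the \emph{coefficients} of $\Phi$ are the numbers $\varphi_j=\Phi(X^{n-j}Y^{n+j})$, for $|j|\leq n$.

\begin{definition}
Let $n\geq3$ be odd and let $Y\in\ft$. A cyclic module has \emph{type $A_n$} with respect to $Y$ if $Y$ has $n$ Jordan blocks of size $n+2$, one of size $1$, and no others. It has \emph{type $B_n$} if $Y$ has $n-1$ Jordan blocks of size $n+3$, one of size $3$, one of size $1$, and no others. In both cases the dimension is $(n+1)^2$.
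\end{definition}

Let $Y$ be a nilpotent operator on a space $V$. Completing $Y$ to an $\mathfrak{sl}_2$-triple gives $V=\bigoplus_\ell Q_\ell(V)\otimes J_\ell$, where $Y$ is a single Jordan block on the $\ell$-dimensional space $J_\ell$. The algebra of operators commuting with $Y$ is the direct sum of $\bigoplus\End Q_\ell(V)$ and a nilpotent ideal, namely its part of positive weight. The component $\bar D$ of an operator $D$ in the first summand is its \emph{Levi part}.

Finally, consider the group
\begin{equation}\label{pres}
\Gamma=\Big\langle a_i,b_i,q_j,d_e\ \Big|\ q_j^{m_j}=1,\ \prod_{i=1}^g[a_i,b_i]\prod_j q_j\prod_e d_e=1\Big\rangle
\end{equation}
of a compact orientable hyperbolic 2-orbifold, where the $d_e$ are the boundary loops, if any. A cocycle with values in a representation $W$ is \emph{parabolic} if it is a coboundary on each $\langle d_e\rangle$. We put
\[
\chi(W)=(2g-2)\dim W+\sum_j\rk(q_j-1)+\sum_e\rk(d_e-1).
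\]

The following theorem is due to Menal-Ferrer and Porti \cite{MFP1}, \cite[Section~4]{MFP2}. In the latter reference it appears in dual form, as a description of bases for $H_1$ and $H_2$.

\begin{theorem}\label{mfp}
Let $v$ be a hyperbolic block, let $W=\Sym^{2r}h_v$ with $r\geq1$, and choose a nontrivial $\gamma_e\in T_e$ for each boundary torus $e$. Then the restriction maps
\[
H^1(G_v;W)\to\bigoplus_e H^1(\langle\gamma_e\rangle;W),\qquad H^2(G_v;W)\to\bigoplus_e H^2(T_e;W)
\]
are isomorphisms.
\end{theorem}

\subsection{Basic lemmas}

In the first two lemmas, $n\geq3$ is odd, $X,Y$ is a basis of $\ft$, and $\Phi\in\OO_{2n}^*$.

\begin{lemma}\label{toeplitz}
Suppose that $\varphi_j=0$ for $|j|\geq2$ and that $\varphi_{-1}\varphi_1\neq0$.
\begin{enumerate}[label=(\alph*)]
\item If $\varphi_0^2/(\varphi_{-1}\varphi_1)\notin[0,4)$, then $(XY)^\mu\Phi$ is nondegenerate for $0\leq\mu\leq n$.
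\item If $\varphi_0^2/(\varphi_{-1}\varphi_1)$ is sufficiently close to $0$, then $\Phi$ is nondegenerate.
\item The forms $X^2\Phi$ and $Y^2\Phi$ are nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
Use monomial bases and reverse the order of the columns. The Gram matrix of $(XY)^\mu\Phi$ is then a tridiagonal Toeplitz matrix of size $r=n-\mu+1$, with determinant
\[
\prod_{i=1}^r\Big(\varphi_0-2\sqrt{\varphi_{-1}\varphi_1}\,\cos\frac{i\pi}{r+1}\Big).
\]
This gives (a). It also gives (b), since no cosine vanishes when $r=n+1$ is even. The matrices in (c) are triangular, with $\varphi_{-1}$ or $\varphi_1$ on the diagonal.
\end{proof}

\begin{lemma}\label{types}
Let $F$ be a functional whose top component $\Phi$ is nondegenerate, and suppose that $\dim E(F)=(n+1)^2$.
\begin{enumerate}[label=(\alph*)]
\item If $Y^{n+2}F=0$ and $\varphi_1\neq0$, then $E(F)$ has type $A_n$ with respect to $Y$.
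\item If $Y^{n+3}F=0$, $\varphi_2\neq0$, and $Y^2\Phi$ is nondegenerate, then $E(F)$ has type $B_n$ with respect to $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{top}), the rank of $Y^i$ on $E(F)$ is at least $\dim E(Y^i\Phi)$. In case (a), we have $X^{n-1}Y^{n+1}\Phi\neq0$, so $Y^{n+1}$ has rank at least $n$. This gives $n$ Jordan blocks of size $n+2$, and one dimension is left over.

In case (b), we obtain in the same way $n-1$ Jordan blocks of size $n+3$, and four dimensions are left over. The annihilator of $F$ lies in $\mm^{n+1}$, so $E(F)/YE(F)$ has dimension at least $n+1$. There are therefore at least two further blocks. The rank of $Y^2$ is at least $n^2$, and the large blocks contribute only $n^2-1$ to it. Hence one of the further blocks has size $3$.
\end{proof}

The next lemma produces modules in which $Y$ has Jordan blocks of all sizes up to the largest, each with high multiplicity.

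\begin{lemma}\label{levi}
Let $E_1,E_2,E_3,E_4$ be modules of types $A_{31},A_{15},A_{15},B_{15}$ with respect to $Y$, let $D\in\ft$ be independent of $Y$, and let
\begin{equation}\label{shape}
V=E_1\oplus\big(E_2\otimes(E_3\oplus E_4)\big).
\end{equation}
Then $V=(P_0\otimes J_{33})\oplus\bigoplus_{\ell=1}^{34}Q_\ell\otimes J_\ell$, where $P_0=Q_{33}(E_1)$ and the dimensions of the $Q_\ell$ are absolute constants, each at least $210$. The Levi part $\bar D$ preserves these spaces. On $P_0$ it is a single Jordan block of size $31$. On $Q_\ell$ it has at most $\frac1{11}\dim Q_\ell$ Jordan blocks, each of size at most $29$.
\end{lemma}

\begin{proof}
Each $Q_\ell(E_i)$ is a subquotient of the cyclic $\C[D]$-module $E_i/YE_i$, so $\bar D$ has at most one Jordan block on it. Let $U=E_3\oplus E_4$. By the Clebsch--Gordan rule,
\[
Q_\ell(E_2\otimes U)=\big(Q_{17}(E_2)\otimes Z_\ell\big)\oplus Q_\ell(U),
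\]
where $Z_\ell$ is the sum of those $Q_j(U)$ for which $J_\ell$ occurs in $J_{17}\otimes J_j$. The operator $\bar D$ acts on the tensor product by the Leibniz rule. The sizes occurring in $J_{17}\otimes(J_{17}\oplus J_{18})$ are $1,\dots,34$, so $a=\dim Z_\ell\geq14$ for these $\ell$, and no larger size occurs.

The first summand has dimension $15a$ and at most $a$ Jordan blocks, each of size at most $29$. The space $Q_\ell(U)$, together with $Q_1(E_1)$ when $\ell=1$, adds at most three blocks of size at most $15$. It remains to note that $a+3\leq15a/11$.
\end{proof}

We now turn to the group $\Gamma$ of (\ref{pres}). The following two lemmas rest on standard computations \cite{Weil,Goldman}.

\begin{lemma}\label{parabolic}
The space of parabolic cocycles with values in $W$ has dimension $\chi(W)+\dim W+\dim (W^*)^\Gamma$. In particular, if $\chi(W)>0$ then some parabolic cocycle is not a coboundary.

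If $h$ is the holonomy of a complete hyperbolic structure of finite area, then $\chi(\Sym^{2r}h)\geq0$ for $r\geq1$. The inequality is strict for $r\geq43$, and already for $r\geq7$ if the boundary is nonempty.
\end{lemma}

\begin{proof}
A parabolic cocycle is given by arbitrary values on the $a_i,b_i$ and by values in $(q_j-1)W$ and $(d_e-1)W$ on the $q_j,d_e$, subject to one linear equation in $W$ coming from the long relation. Suppose a linear functional kills the image of the linear map defining this equation. Going through the factors of the relation from left to right, we find that it is invariant under each generator in turn. The converse is clear. Thus the cokernel of this map is dual to $(W^*)^\Gamma$, which gives the formula.

For $W=\Sym^{2r}h$ there are no invariants in $W$ or $W^*$, so $\chi(W)$ is the codimension of the coboundaries and is nonnegative. Here $\rk(d_e-1)=2r$ and $\rk(q_j-1)=2r-2\lfloor r/m_j\rfloor$. Hence $\chi(W)\geq2r\alpha-2$, where $-\alpha$ is the orbifold Euler characteristic. We always have $\alpha\geq1/42$, and $\alpha\geq1/6$ if the boundary is nonempty.
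\end{proof}

\begin{lemma}\label{open}
Let $\sigma:\Gamma\to K_1$ be a homomorphism to a complex linear algebraic group, and let $K_0$ be a closed normal subgroup whose Lie algebra has no nonzero $\Gamma$-invariant linear functional. If each $u_e\in K_0\sigma(d_e)$ is sufficiently close to $\sigma(d_e)$, then there is a homomorphism $\sigma':\Gamma\to K_1$, equal to $\sigma$ modulo $K_0$, with $\sigma'(d_e)$ conjugate to $u_e$ for each $e$.
\end{lemma}

\begin{proof}
Multiply the $\sigma(a_i),\sigma(b_i)$ by variable elements of $K_0$, and conjugate the $\sigma(q_j),u_e$ by variable elements of $K_0$. The long relator becomes a $K_0$-valued function of these variables. When $u_e=\sigma(d_e)$, its derivative at the identity has the same image as the linear map in the previous proof, so it is surjective. The implicit function theorem now applies.
\end{proof}

Our last lemma deals with connected sums. The point is that the bound does not depend on the number of factors.

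\begin{lemma}\label{free}
A free product of finitely many groups in $\DD(N-1)$ lies in $\DD\big(\frac12N(N+1)+1\big)$.
\end{lemma}

\begin{proof}
Adding a trivial summand, we may assume that the factors $G_i<\SL^\pm(N,\R)$ do not contain $-I$. They act on symmetric matrices by $a\mapsto gag^T$, and after an algebraic conjugation we may assume that $I$ has trivial stabilizer in each $G_i$. Let them act on the direct sum of the symmetric matrices and a trivial line, and put $w=(I,1)$ and $\lambda(a,t)=\tr a-Nt$. Then $\lambda(w)=0$. For $g\in G_i\setminus\{1\}$ we have $\tr(gg^T)>N$, so by discreteness $\lambda(gw)\geq c\|g\|$ for some constant $c>0$, where $\|g\|$ is the operator norm in this representation.

Let $U$ be the set of $y$ with $\|y-tw\|<\epsilon|t|$ for some $t$, and let $U'$ be the set of $y\neq0$ with $|\lambda(y)|\geq c'\|y\|$. Choose $c'$ small and then $\epsilon$ small. Then $U\cap U'=\emptyset$, and $gU\subset U'$ for all $g$ as above. For a large integer $s$, the map $A=1+s\,w\otimes\lambda$ satisfies $A^kU'\subset U$ for all $k\neq0$.

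The set $U_0=\bigcap_iA^iU$ is an open neighborhood of $w$. A nontrivial reduced word in the groups $A^iG_iA^{-i}$ maps $U_0$ into some $A^iU'$, which is disjoint from $U_0$. So these groups generate their free product, and it is discrete.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We first construct matching representations of the blocks of a manifold in $\mathfrak M$ (Theorems \ref{hyp} and \ref{seif}). We then prove the bending theorem (Theorem \ref{bend}) and combine the three.

\begin{theorem}\label{hyp}
Let $M\in\mathfrak M$, let $n\geq3$ be odd, and fix one of the types $A_n$, $B_n$. Then each hyperbolic block $v$ has a representation $\rho_v$ of dimension $(n+1)^2$ and an operator $x_v$ commuting with $\rho_v(G_v)$, both defined over $\Qb$, such that:
\begin{enumerate}[label=(\roman*)]
\item the composition factors of $\rho_v$ are $n+2$ copies of $\Sym^{n-1}h_v$ and one trivial representation;
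\item each $\rho_v|_{T_e}$ is a cyclic module, on which $x_v$ acts as an element of $X_e+\mm^2$;
\item if both sides of a torus are hyperbolic, then the two modules are isomorphic;
\item if the other side of $e$ is Seifert, then $\rho_v|_{T_e}$ has the chosen type with respect to $X_{\bar e}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The construction uses only linear algebra and the extraction of square roots, so every choice below can be made over $\Qb$.

\proofstep{1}{a nilpotent Lie algebra}
Let $S$ be the $n$-dimensional irreducible representation of $\PSL(2,\C)$. It has a basis $s_0,\dots,s_{n-1}$ on which the standard nilpotents act by $L_+s_j=s_{j+1}$ and $L_-s_j=j(n-j)s_{j-1}$, and an invariant symmetric form $\langle s_i,s_j\rangle=(-1)^i\delta_{i+j,n-1}$. Give $A=\C[x]/(x^{n+2})$ the symmetric form $\langle x^a,x^b\rangle=(-1)^a\delta_{a+b,n+1}$. We work on the orthogonal sum
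\[
V=(S\otimes A)\oplus\C\tau,\qquad\langle\tau,\tau\rangle=1,
\]
of dimension $(n+1)^2$, where $\tau$ is fixed by $\PSL(2,\C)$ and killed by $x$. The operators $x$ and $L_\pm$ are skew. Grade $V$ by $\deg(s_j\otimes x^a)=j+a$ and $\deg\tau=n$. The form pairs degree $j$ with degree $2n-j$, and $x,L_+,L_-$ have degrees $1,1,-1$.

For $s\in S$, define a skew operator
\[
\theta_s(y)=\langle y,s\otimes x^{n+1}\rangle\,\tau-\langle y,\tau\rangle\,s\otimes x^{n+1}.
\]
Let $\nn$ be spanned by the $\theta_s$ and the skew elements of $\mathfrak{sl}(S)\otimes xA$. Since $x\theta_s=\theta_sx=0$ and $\theta_s\theta_{s'}\in\End(S)\otimes x^{n+1}$, this is a Lie algebra commuting with $x$. It has a second grading $\nn=\bigoplus_{i\geq1}\nn_i$, which we call \emph{height}: elements of $\mathfrak{sl}(S)\otimes x^i$ have height $i$, and the $\theta_s$ have height $(n+1)/2$.

Each $\nn_i$ is a representation of $\PSL(2,\C)$ with no trivial summand. The highest weight vectors of $\nn$ are spanned by $\theta_{s_{n-1}}$ and the $L_+^rx^i$, where $1\leq r\leq n-1$, $1\leq i\leq n+1$, and $r+i$ is odd. The degree of each of these exceeds its height. Let $\Xi\subset\nn$ be spanned by $\theta_{s_0}$ and by those $L_-^rx^i\in\nn$ with $i>r$. The degree of each of these is odd, positive, and less than its height.

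Given $\xi\in\Xi$, we extend each of the highest weight vectors $\eta$ above to an element $\hat\eta\in\nn$ commuting with $L_++\xi$. For $\eta=L_+^rx^i$, take $(L_++\xi)^rx^i$ and subtract its component in $1\otimes A$. For $\eta=\theta_{s_{n-1}}$, note that $[\theta_{s_0},\eta]\in\nn_{n+1}$ has weight zero, so it equals $-[L_+,\beta]$ for some $\beta\in\nn_{n+1}$ of degree $n$. We take $\hat\eta=\eta+\lambda\beta$, where $\lambda$ is the coefficient of $\theta_{s_0}$ in $\xi$. In both cases $\hat\eta-\eta$ has greater height than $\eta$, and no component of $\hat\eta$ has smaller degree than $\eta$. The component of $\hat\eta$ of degree $m$ involves only components of $\xi$ of degree less than $m$. We extend $\eta\mapsto\hat\eta$ linearly.

\proofstep{2}{lifting the holonomy}
Fix a hyperbolic block $v$. For each of its boundary tori, let $D_e\in\ft_e$ span the kernel of $\psi_v$, so that $X_e,D_e$ is a basis. Let $H=\exp(\nn)\rtimes\PSL(2,\C)$, and let $\xi=(\xi_e)$ be any family of elements of $\Xi$.

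We claim that $h_v$ lifts to a homomorphism $\rho_\xi:G_v\to H$ whose restriction to each $T_e$ is conjugate in $H$ to the one given by
\begin{equation}\label{model}
D_e\mapsto L_++\xi_e,\qquad X_e\mapsto c_e=\hat\eta_e,
\end{equation}
for some $\eta_e\in\nn$ commuting with $L_+$. We also claim that the component of $\eta_e$ of height $i$ can be chosen as a function of the components of $\xi$ of height at most $i$.

We construct the lift in $H_i=H/\exp(\nn_{>i})$ by induction on $i$; for $i=0$ it is $h_v$. Suppose it has been constructed in $H_{i-1}$, together with the components of the $\eta_e$ of height less than $i$. With these $\eta_e$, formula (\ref{model}) defines a homomorphism $T_e\to H$. So the obstruction in $H^2(G_v;\nn_i)$ to lifting to $H_i$ vanishes on every $T_e$, and by Theorem \ref{mfp} it vanishes. After conjugation, a lift differs from (\ref{model}) on $T_e$ by a cocycle with values in $\nn_i$. By Theorem \ref{mfp} again, we can alter the lift so that each of these cocycles is a coboundary on $\langle\gamma_e\rangle$.

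Let $W$ be an irreducible summand of $\nn_i$, with highest weight vector $\eta$. The space $H^1(T_e;W)$ has dimension $2$, since $H^0$ and $H^2$ have dimension $1$. It maps onto $H^1(\langle\gamma_e\rangle;W)\cong\C$. The cocycle $t\mapsto\psi_v(t)\eta$ lies in the kernel, because $\eta\in(\gamma_e-1)W$. It is not a coboundary on $T_e$, because $X_e$ acts as zero on $W$ while $\psi_v(X_e)=1$. So it spans the kernel. After a further conjugation by an element of $\exp(\nn_i)$, the lift therefore differs from (\ref{model}) only by the addition to $\eta_e$ of a highest weight vector of height $i$. Everything at this stage depends only on $\xi$ modulo $\nn_{>i}$, and both claims follow.

Combining this with Step 1, we obtain:
\begin{itemize}
\item[$(\ast)$] all components of $c_e$ have degree at least $2$, and the component of degree $m$ depends only on components of $\xi$ of degree less than $m$.
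\end{itemize}
We set $\rho_v(g)=\exp(\psi_v(g)x)\rho_\xi(g)$ and $x_v=x$. Then (i) holds, and $\rho_v|_{T_e}$ is the module $V$ on which $D_e$ acts as $L_++\xi_e$ and $X_e$ acts as $x+c_e$. It remains to choose $\xi$.

\proofstep{3}{the boundary modules}
We drop the index $e$ from $X$ and $D$. Let $y_0=s_0\otimes1$ and $F^e(p)=\langle p\,y_0,y_0\rangle$. This functional vanishes in degrees above $2n$. It vanishes in odd degrees, because $X$ and $D$ act by commuting skew operators. Write $\xi^{(k)}$ for the component of $\xi$ of degree $k$. We claim the following.
\begin{enumerate}[label=(\alph*)]
\item By choosing $\xi_e^{(1)}$, we can make $F^e_{2n}$ any form that takes the value $1$ on $X^{n+1}D^{n-1}$ and vanishes on the other monomials $X^{2n-b}D^b$ with $b\leq n$.
\item Let $j\geq2$ be even and $m=2n-j$. Then $F^e_m$ depends only on $\xi_e^{(j+1)}$ and on the components of $\xi$ of lower degree. If $m>n$, then by varying $\xi_e^{(j+1)}$ we can add to $F^e_m$ any form vanishing on $X^{m-n}\OO_n$.
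\end{enumerate}

Expand $F^e(X^aD^b)$, where $a+b=2n-j$, as a sum over products of homogeneous operators of total degree $2n$. By $(\ast)$, products involving $c_e$ do not occur if $j=0$, and in general they depend only on components of $\xi$ of degree at most $j$. This proves the first assertion of (b), and allows us to ignore $c_e$ from now on.

Give $s_i\otimes x^a$ the index $i$ and $\tau$ the index $(n-1)/2$. A product contributes only if it raises the index by exactly $n-1$. The operator $L_+$ raises the index by $1$, the operator $L_-^rx^i$ lowers it by $r$, and $\theta_{s_0}$ lowers it by $(n-1)/2$. For $b\leq n$, the only product that contributes is therefore $x^{n+1}L_+^{n-1}$, and it contributes $1$.

Now let $b=n+r$ with $1\leq r\leq n-1$, and let $t_k$ be the coefficient of $L_-^kx^{k+j+1}$ in $\xi_e^{(j+1)}$. The $t_k$ with $k>r$ do not occur in $F^e(X^aD^b)$. The coefficient $t_r$ occurs only through the term
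\[
t_r\sum_{p+q=b-1}\langle L_+^pL_-^rL_+^qs_0,s_0\rangle,
\]
and this sum is positive. The values of $F^e$ on these monomials thus depend triangularly on the $t_k$, and can be prescribed freely. If $j\geq2$, the range $1\leq r\leq n-j$ accounts for all monomials outside $X^{m-n}\OO_n$, which proves (b). If $j=0$, the monomial $D^{2n}$ remains. In degree $2n$, the coefficient $\lambda$ of $\theta_{s_0}$ affects only this monomial, through the product $L_+^{n-1}\theta_{s_0}^2L_+^{n-1}$, which contributes $-\lambda^2$. This proves (a).

Suppose that $F^e_{2n}$ is nondegenerate. The submodule $\OO y_0$ maps onto $E(F^e)$, which by (\ref{top}) has dimension at least $\dim V$. Hence
\begin{equation}\label{iso}
V=\OO y_0\cong E(F^e).
\end{equation}
The operator $c_e$ commutes with $\OO$, so it acts as some element of $\OO$. This element lies in $\mm^2$, since $c_ey_0$ has degree at least $2$ while $y_0,Xy_0,Dy_0$ are independent modulo such vectors. So (ii) holds.

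\proofstep{4}{matching}
We choose $\xi^{(1)},\xi^{(3)},\dots$ in turn, for all hyperbolic blocks at once. By (b), at each stage the tori can be treated independently, and earlier stages are not disturbed. Let $e$ bound a hyperbolic block $v$. Put $X=X_e$, $Y=X_{\bar e}$, and $s=\psi_v(Y)$. Since $D_e$ is proportional to $Y-sX$, statement (a) says that $F^e_{2n}$ can be made a nonzero multiple of any form $\Phi$ whose coefficients satisfy
\begin{equation}\label{admissible}
\varphi_j=0\ \text{ for }j\leq-2,\qquad\varphi_{-1}\neq0,\qquad\varphi_0=ns\,\varphi_{-1}.
\end{equation}

Suppose first that the block $v'$ on the other side is hyperbolic, and put $s'=\psi_{v'}(X)$. Both $s$ and $s'$ are nonzero, since $X$ and $Y$ span nonreal lines. We claim that $ss'\notin[0,1)$. If $\psi_v$ and $\psi_{v'}$ are proportional on $\ft_e$, then $ss'=1$. Otherwise $\zeta=\psi_v/\psi_{v'}$ is a real projective coordinate on $\mathbb P(\ft_e)$, and $ss'=\zeta(Y)/\zeta(X)$. This is a ratio of points in opposite half-planes, so it does not lie in $[0,\infty)$.

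Let $\Phi$ have coefficients $(\varphi_{-1},\varphi_0,\varphi_1)=(1/s,n,1/s')$ and no others. It satisfies (\ref{admissible}) and the corresponding condition for $\bar e$, so we can make both $F^e_{2n}$ and $F^{\bar e}_{2n}$ multiples of it. By Lemma \ref{toeplitz}(a), all the forms $(XY)^\mu\Phi$ are nondegenerate.

We now arrange that $F^e=uF^{\bar e}$ for some $u\in\OO$ with nonzero constant term and only even components. At the stage $m=2n-j$, we are free to choose $\xi_e^{(j+1)}$, $\xi_{\bar e}^{(j+1)}$, and the component of $u$ of degree $j$. The changes that these produce in $(F^e-uF^{\bar e})_m$ form a subspace of $\OO_m^*$, and we must show that it is the whole space. Let $p\in\OO_m$ be killed by this subspace. Then $p\Phi=0$, so $p=0$ if $m\leq n$. If $m=n+\mu$ with $\mu>0$, then by (b) $p$ is divisible by both $X^\mu$ and $Y^\mu$. Thus $p=(XY)^\mu p'$, where $p'$ has degree $n-\mu$ and annihilates the nondegenerate form $(XY)^\mu\Phi$ of degree $2(n-\mu)$. So again $p=0$. By (\ref{iso}), this proves (iii).

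Suppose now that the other side is Seifert. Take $\varphi_{-1}=1$, $\varphi_0=ns$, and $\varphi_1$ a large integer. For type $A_n$, let the other coefficients be zero and put $k=n+2$. For type $B_n$, let $\varphi_2$ be a small nonzero rational number, let the others be zero, and put $k=n+3$. Then (\ref{admissible}) holds and $Y^k\Phi=0$. By Lemma \ref{toeplitz} and continuity, $\Phi$ and $Y^2\Phi$ are nondegenerate. For $k\leq m<2n$, the subspaces $Y^k\OO_{m-k}$ and $X^{m-n}\OO_n$ of $\OO_m$ intersect trivially, because $k>n$. By (b), we can therefore arrange that $Y^kF^e=0$. Now (iv) follows from (\ref{iso}) and Lemma \ref{types}.
\end{proof}

\begin{theorem}\label{seif}
Let $v$ be a Seifert block. For each boundary torus $e$, let $V_e$ be a module over $\Qb$ as in Lemma \ref{levi}, with $Y=f_v$. Then there is a representation $\rho_v$ of $G_v$ over $\Qb$ with $\rho_v|_{T_e}\cong V_e$ for all $e$. It has $33$ composition factors isomorphic to $\Sym^{30}h_v$, and on every other composition factor the ideal $\mm^{30}$ of each boundary torus acts as zero.
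\end{theorem}

\begin{proof}
Write $\Gamma=G_v/\langle f_v\rangle$ as in (\ref{pres}). By Lemma \ref{levi}, we may identify all the $V_e$ with one space
\[
V=(P_0\otimes J_{33})\oplus\bigoplus_{\ell=1}^{34}Q_\ell\otimes J_\ell
\]
carrying one operator $Y$. Let $K$ be the centralizer of $Y$ in $\GL(V)$, with unipotent radical $R$, and let
\[
K_0=\prod_\ell\SL(Q_\ell)\ltimes R,\qquad K_1=\SL(P_0)\ltimes K_0 .
\]
Choose a lift $\tilde d_e\in T_e$ of $d_e$. Let $u_e\in K_1$ be the product of its action on $V_e$ with $\exp(-\psi_v(\tilde d_e)Y)$.

It suffices to find $\sigma':\Gamma\to K_1$, with component $\Sym^{30}h_v$ in $\SL(P_0)$, such that each $\sigma'(d_e)$ is conjugate in $K$ to $u_e$. Indeed, $\rho_v(g)=\exp(\psi_v(g)Y)\sigma'(g)$ then has the required restrictions, and its composition factors are as stated by Lemma \ref{levi}. The existence of $\sigma'$ amounts to the solvability of polynomial equations over $\Qb$, so by the Nullstellensatz we may work over $\C$.

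\proofstep{1}{a representation with smaller boundary values}
Let $a\in\{9,11\}$. Consider the homomorphisms $\Gamma\to\SL(a,\C)$ that send each $q_j$ and $d_e$ into the same conjugacy class as $\Sym^{a-1}h_v$ does. Every component of this variety has dimension at least $\chi(\mathfrak{sl}_a)+\dim\SL(a,\C)$. Here $\mathfrak{sl}_a=\bigoplus_{r=1}^{a-1}\Sym^{2r}h_v$, so $\chi(\mathfrak{sl}_a)>0$ by Lemma \ref{parabolic}. The variety therefore contains infinitely many pairwise nonisomorphic irreducible representations.

Since $\dim Q_\ell\geq210$, we can write each $Q_\ell$ as a sum of subspaces of dimensions $9$ and $11$, using both. Let $\Gamma$ act on all these subspaces by pairwise nonisomorphic irreducible representations of the above kind, and on $P_0$ by $\Sym^{30}h_v$. We obtain $\sigma_0:\Gamma\to K_1$ and an invariant decomposition $V=\bigoplus_{i\geq0}P_i\otimes J_{\ell_i}$.

Call $j$ a \emph{sink} if $\dim P_j=11$, and a \emph{source} otherwise. Draw an arrow from a source $i\neq0$ to a sink $j$ whenever $|\ell_i-\ell_j|\leq1$, and from $0$ to each sink with $\ell_j=32$. For each arrow, let $\iota_{ij}:J_{\ell_i}\to J_{\ell_j}$ be the identity, the inclusion, or the projection. The number $\chi(\Hom(P_i,P_j))$ depends only on the conjugacy classes of the images of the $q_j$ and $d_e$. It is thus a sum of terms $\chi(\Sym^{2r}h_v)$ with $r\geq1$, including $r=9$, and so it is positive. Choose a parabolic cocycle $\omega_{ij}$ with values in $\Hom(P_i,P_j)$ that is not a coboundary, and put
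\[
\sigma(\gamma)=\Big(1+\sum_{i\to j}\omega_{ij}(\gamma)\otimes\iota_{ij}\Big)\sigma_0(\gamma).
\]
No two arrows can be composed, so $\sigma$ is a homomorphism to $K_1$. It equals $\sigma_0$ modulo $K_0$, and $\sigma(d_e)$ is conjugate to $\sigma_0(d_e)$ by an element of $K_0$.

\proofstep{2}{Lemma \ref{open} applies to $\sigma$}
Let $\lambda$ be a $\sigma(\Gamma)$-invariant linear functional on the Lie algebra $\kk_0$ of $K_0$. Let $\kk$ be obtained from $\kk_0$ by adding the scalars on each $Q_\ell$. Write $\kk=\kk^+\oplus\kk^0\oplus\kk^-$, where $\kk^+$ maps sources to sinks, $\kk^-$ maps sinks to sources, and $\kk^0$ preserves both. On $\kk^+$ the group $\Gamma$ acts through $\sigma_0$, so $\lambda$ vanishes there by Schur's lemma. The extension of $\lambda$ to $\kk$ by zero on the scalars is therefore still invariant.

On $\kk^0$, the functional $\lambda$ is now invariant under $\sigma_0(\Gamma)$. So it vanishes on maps between distinct summands, and $\lambda(a\otimes Y^r)=\lambda_i(r)\tr a$ for $a\in\End P_i$, for some numbers $\lambda_i(r)$. (For $i=0$, only $r\geq1$ occurs.)

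Let $i\to j$ be an arrow, and let $\iota':J_{\ell_j}\to J_{\ell_i}$ commute with $Y$ and satisfy $\iota'\iota_{ij}=Y^r$ and $\iota_{ij}\iota'=Y^r$. Such a map exists for every $r\geq1$, and also for $r=0$ if $\ell_i=\ell_j$. For $b\in\Hom(P_j,P_i)$, invariance of $\lambda$ gives
\[
\lambda(b\otimes\iota')-\lambda(\gamma b\otimes\iota')=\big(\lambda_j(r)-\lambda_i(r)\big)\tr\big(\omega_{ij}(\gamma)\,\gamma b\big),
\]
where $\gamma$ acts on $b$ through $\sigma_0$. Write $\lambda(b\otimes\iota')=\tr(ab)$ with $a\in\Hom(P_i,P_j)$. The equation then says that $\gamma a-a=(\lambda_j(r)-\lambda_i(r))\,\omega_{ij}(\gamma)$. Since $\omega_{ij}$ is not a coboundary, $\lambda_i(r)=\lambda_j(r)$.

The arrows form a connected graph, and $Y=0$ on $J_1$. So $\lambda_i(r)=0$ for all $r\geq1$. Likewise, $\lambda_i(0)$ depends only on $\ell_i$ for $i\neq0$. Thus $\lambda$ vanishes on $\kk^0\cap\kk_0$. It is then invariant under $\sigma_0(\Gamma)$ on $\kk^-$, and so vanishes there too.

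\proofstep{3}{reaching the given boundary values}
Since the Levi part of $u_e$ has at most $\frac1{11}\dim Q_\ell$ Jordan blocks on $Q_\ell$, its Jordan type dominates every partition of $\dim Q_\ell$ into parts of size at most $11$. The closure of its conjugacy class therefore contains $\sigma_0(d_e)|_{Q_\ell}$. After conjugating each $u_e$ in $K$, we may thus assume that its Levi part equals $\sigma_0(d_e)$ on $P_0$ and is as close as we like to $\sigma_0(d_e)$ on each $Q_\ell$.

The diagonal one-parameter group of the $\mathfrak{sl}_2$-triple normalizes $K$, fixes Levi parts, and contracts $R$. So it contains an element $\delta$ such that $\delta u_e\delta^{-1}$ is as close as we like to $\sigma_0(d_e)$, for all $e$ at once. A conjugate of $\delta u_e\delta^{-1}$ under $K_0$ is then close to $\sigma(d_e)$. We apply Lemma \ref{open} to these elements, and conjugate the resulting homomorphism by $\delta^{-1}$ to obtain $\sigma'$.
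\end{proof}

\begin{theorem}\label{bend}
Let a group $G$ act on a tree, and let $\rho$ be a representation of $G$ on a real vector space preserving a symmetric bilinear form. Suppose that $v\mapsto w_v$ is an equivariant map from vertices to vectors such that
\[
\langle w_u,w_v\rangle\ \begin{cases}=0&\text{if }d(u,v)\leq1,\\ \geq1&\text{if }d(u,v)=2,\\ \geq0&\text{if }d(u,v)\geq3.\end{cases}
\]
Then there are a representation $\rho'$ on the same space, preserving the form, and a $\rho'$-equivariant map $v\mapsto w'_v$, such that $\langle w'_v,w'_v\rangle=0$ and
\[
\langle w'_u,w'_v\rangle\geq2^{\,d(u,v)-2}\qquad\text{whenever }d(u,v)\geq2.
\]
If the form, $\rho$, and the $w_v$ have algebraic entries, then so does $\rho'$.
\end{theorem}

\begin{proof}
For adjacent vertices $u,v$, define
\[
B(u,v)\,y=y+3\big(\langle y,w_u\rangle w_v-\langle y,w_v\rangle w_u\big).
\]
Since $w_u$ and $w_v$ span a totally isotropic subspace, this is an isometry fixing both vectors, with inverse $B(v,u)$. For any path $v_0,\dots,v_m$, put $B(v_0,v_m)=B(v_0,v_1)\cdots B(v_{m-1},v_m)$; this depends only on the endpoints. Fix a vertex $o$, and set
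\[
\rho'(g)=B(o,go)\rho(g),\qquad w'_v=B(o,v)w_v.
\]
Since $\rho(g)B(u,v)\rho(g)^{-1}=B(gu,gv)$, the map $\rho'$ is a representation and $w'$ is equivariant. Moreover, $\langle w'_u,w'_v\rangle=\langle B(v,u)w_u,w_v\rangle$.

Let $v_0,v_1,\dots,v_m$ be a geodesic. Write $w_j=w_{v_j}$, $y_j=B(v_j,v_0)w_0$, and $t_j=\langle y_j,w_j\rangle$, so that $t_j=\langle w'_{v_0},w'_{v_j}\rangle$. Then $t_0=t_1=0$ and $t_j=\langle y_{j-1},w_j\rangle$, and hence
\[
y_j=y_{j-1}+3(t_jw_{j-1}-t_{j-1}w_j).
\]
Summing these equations and pairing with $w_{j+1}$, which is orthogonal to $w_j$, we get
\begin{equation}\label{recursion}
t_{j+1}=\langle w_0,w_{j+1}\rangle+3\sum_{i=1}^{j-1}(t_{i+1}-t_{i-1})\langle w_i,w_{j+1}\rangle.
\end{equation}
In particular, $t_2\geq1$. Let $j\geq2$, and suppose that $t_{i+1}\geq2t_i\geq0$ for all $i<j$. Then every term of (\ref{recursion}) is nonnegative. Keeping only the term $i=j-1$ gives
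\[
t_{j+1}\geq3(t_j-t_{j-2})\geq\tfrac94t_j\geq2t_j .
\]
By induction, $t_m\geq2^{m-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the main case, in which $M\in\mathfrak M$. Let $G=\pi_1(M)$ and $d=32^2+2\cdot16^4$. We show that $G\in\DD(d^4)$.

\proofstep{1}{a representation of $G$}
Apply Theorem \ref{hyp} with the types $A_{31},A_{15},A_{15},B_{15}$. On each hyperbolic block, combine the four representations as in (\ref{shape}) to obtain one of dimension $d$. This assigns a module of the form (\ref{shape}) to every torus with a hyperbolic side.

If both sides of a torus are Seifert, let $X,Y$ be the two fibers, and build a module of the form (\ref{shape}) from modules $E(\Phi)$. For type $A_n$ take $\varphi_{\pm1}=1$, with the other coefficients zero. For type $B_n$ let $\varphi_{\pm2}$ also be a small nonzero rational number. By Lemmas \ref{toeplitz} and \ref{types}, these modules have the required types with respect to both $X$ and $Y$.

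Theorem \ref{seif} extends all these modules over the Seifert blocks. The representations of the blocks now agree on the tori, so they assemble to a representation $\rho$ of $G$ over $\Qb$, on a space $V$ of dimension $d$. The stabilizer of each edge of the Bass--Serre tree preserves a decomposition $V=E_1\oplus V'$ as in (\ref{shape}). At a hyperbolic endpoint, this is the decomposition preserved by the vertex group.

\proofstep{2}{invariant operators}
For each vertex $u$ of the tree, we define an operator $a_u$ commuting with the stabilizer $G_u$, equivariantly in $u$. If $u$ is Seifert, let $a_u=(\log\rho(f_u))^{30}$. If $u$ is hyperbolic, let $a_u$ be $x_u^{30}$ on $E_1$ and zero on $V'$.

Consider an edge joining $u$ to $v$, and let $X_u\in\ft$ be the vector $X_e$ belonging to the side of $u$. By Theorem \ref{hyp}(ii), $a_u$ acts on $E_1$ as an element of $X_u^{30}+\mm^{31}$, and on $V'$ as an element of $\mm^{30}$. In particular, $a_u$ and $a_v$ are commuting nilpotent operators, so
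\begin{equation}\label{near}
\tr(a_u^2)=\tr(a_ua_v)=0.
\end{equation}

Now let $u\neq u'$ be neighbors of $v$. We claim that $\tr(a_ua_{u'})=\tr(X_u^{30}X_{u'}^{30})$. If $v$ is hyperbolic, then $a_u$ and $X_u^{30}$ preserve composition series of the $G_v$-modules $E_1$ and $V'$, and they agree on the factors, which have dimension at most $31$ and $29$ respectively. If $v$ is Seifert, then all four operators commute with $\log\rho(f_v)$, and $a_u-X_u^{30}$ has zero Levi part by Lemma \ref{levi}. The same holds for $u'$, and the claim follows in both cases.

Only the $33$ composition factors $\Sym^{30}h_v$ contribute to the second trace. Let $\nu_u\in\mathfrak{sl}(2,\C)$ be the image of $X_u$ under the logarithm of $h_v$. Then
\[
\tr(a_ua_{u'})=C\,\tr(\nu_u\nu_{u'})^{30}
\]
for an absolute constant $C\neq0$. Since the vectors $X_e$ and $X_{\bar e}$ of an edge are independent, $\nu_u$ is a nonzero multiple of the logarithm of a parabolic element of $h_v(G_v)$. There are finitely many orbits of edges, so the multiples can be taken from a finite set.

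The parabolic elements attached to $u$ and $u'$ have distinct fixed points and lie in the discrete group $h_v(G_v)$. By Shimizu's lemma \cite{Shimizu}, the trace of the product of their logarithms has absolute value at least $1$. After multiplying all the $a_u$ by one large integer, we therefore have
\begin{equation}\label{far}
|\tr(a_ua_{u'})|\geq1\qquad\text{whenever }d(u,u')=2.
\end{equation}

\proofstep{3}{discreteness}
The tensors $a\otimes\bar a$, with $a\in\End V$, span a real form of $\End V\otimes\overline{\End V}$, of dimension $d^4$. The group $G$ acts on it by conjugation, with algebraic entries, and preserves the nondegenerate symmetric form determined by
\[
\langle a\otimes\bar a,\,b\otimes\bar b\rangle=|\tr(ab)|^2.
\]
By (\ref{near}) and (\ref{far}), the vectors $w_v=a_v\otimes\bar a_v$ satisfy the hypotheses of Theorem \ref{bend}. Let $\rho'$ and $w'$ be as in that theorem. Since $\rho'$ preserves a nondegenerate form, it takes values in $\SL^\pm(d^4,\R)$.

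Let $\Sigma$ consist of two adjacent vertices together with two further neighbors of each. If $\rho'(g)$ is sufficiently close to the identity, then $\langle w'_v,w'_{gv}\rangle<1$, and hence $d(v,gv)\leq1$, for all $v\in\Sigma$. The set $\Sigma$ does not lie on a line, so $g$ cannot be hyperbolic on the tree. An elliptic element moves every vertex an even distance, so $g$ fixes $\Sigma$ pointwise.

Two distinct edge stabilizers at a hyperbolic vertex intersect trivially. At a Seifert vertex they intersect in the fiber subgroup, and the fiber subgroups of adjacent Seifert vertices intersect trivially. Hence $g=1$. Thus $\rho'$ is faithful and discrete, and $G\in\DD(d^4)$.

\proofstep{4}{irreducible manifolds}
Let $M$ be closed, orientable, and irreducible. We show that $\pi_1(M)\in\DD(2d^4)$.

Suppose first that $M$ is not geometric. Fiber each JSJ piece that is a twisted $I$-bundle over the Klein bottle over the M\"obius band. The action of each Seifert piece's group on its fiber is a homomorphism to $\{\pm1\}$ that is trivial on the boundary, so these homomorphisms extend to one on $\pi_1(M)$. In the corresponding cover, of degree at most $2$, the bases are orientable and the twisted $I$-bundles become products $T^2\times I$, which we collapse to tori. A fiber adjacent to such an $I$-bundle differs from both of its fiber slopes, by minimality of the JSJ decomposition. These two slopes are the eigendirections of the deck involution, so fibers remain nonparallel across the new tori. The cover lies in $\mathfrak M$, and Step 3 applies.

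Now suppose that $M$ is geometric. If $M$ is spherical or hyperbolic, then $\pi_1(M)\in\DD(4)$. If $M$ is Euclidean, Nil, or Sol, then $\pi_1(M)$ has a subgroup $\Z^2\rtimes\Z$ of index at most $12$, and this subgroup embeds in $\GL(5,\Z)$.

In the remaining cases, a subgroup $G$ of index at most $2$ is a central extension of a cocompact Fuchsian group $\Gamma$ by $\langle f\rangle\cong\Z$. Choose a Fuchsian holonomy $h$ with algebraic entries. It suffices to find a real representation of $G$, with algebraic entries, determinant $1$, and dimension at most $89$, sending $f$ to a nontrivial unipotent matrix; its sum with $\Sym^2h$ is then faithful and discrete. If the rational Euler class vanishes, we use a homomorphism $G\to\Z$ that is nonzero on $f$.

Otherwise, let $W=\Sym^{86}h$, over the real algebraic numbers. By Lemma \ref{parabolic} and Poincar\'e duality, there are cocycles $\omega$ and $\omega'$, with values in $W$ and $W^*$, whose cup product is nonzero. This product is a multiple of the Euler class, so it vanishes on $G$. Hence there is a representation of $G$ of the block form
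\[
\begin{pmatrix}1&\omega'&c\\0&\Sym^{86}h&\omega\\0&0&1\end{pmatrix}.
\]
Here $c(f)\neq0$, since otherwise the representation would descend to $\Gamma$ and the cup product would vanish.

\proofstep{5}{the general case}
The fundamental group of a closed orientable 3-manifold is a free product of infinite cyclic groups and of groups treated in Step 4. By Lemma \ref{free}, all such groups lie in $\DD(N')$, where $N'=(2d^4+1)(d^4+1)+1$. Passing to the orientation cover, we see that all closed 3-manifold groups lie in $\DD(2N')$. A compact manifold with boundary is a retract of its double, so the same holds for all compact 3-manifold groups.

Finally, $\SL^\pm(2N',\R)$ is a closed subgroup of $\SL(2N'+1,\R)$, and the entries of a finitely generated group of algebraic matrices lie in a number field. The theorem therefore holds with $N=2N'+1<10^{42}$.
\end{proof}

\begin{remark}
The large constants come from the Seifert blocks and from connected sums. If all blocks of $M\in\mathfrak M$ are hyperbolic, we may use Theorem \ref{hyp} alone, with $n=3$ and $a_u=x_u^2$. Steps 2 and 3 then give $\pi_1(M)\in\DD(16^4)$.
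\end{remark}

\begin{thebibliography}{MFP14}

\bibitem[Ago13]{Agol}
I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves, and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[AFW15]{AFW}
M.~Aschenbrenner, S.~Friedl, and H.~Wilton, \emph{3-Manifold Groups}, EMS Series of Lectures in Mathematics, 2015; see also arXiv:1205.0202.

\bibitem[BKR]{K3}
R.~\.I.~Baykur, R.~C.~Kirby, and D.~Ruberman (eds.), \emph{K3: A New Problem List in Low-Dimensional Topology}.

\bibitem[But14]{Button}
J.~O.~Button, \emph{A 3-manifold group which is not four dimensional linear}, J. Pure Appl. Algebra \textbf{218} (2014), 1604--1619.

\bibitem[DGK24]{DGK}
J.~Danciger, F.~Gu\'eritaud, and F.~Kassel, \emph{Combination theorems in convex projective geometry}, preprint (2024).

\bibitem[Dou21a]{DoubaVU}
S.~Douba, \emph{Virtually unipotent curves in some non-NPC graph manifolds}, arXiv:2101.06797.

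\bibitem[Dou21b]{DoubaCAT}
S.~Douba, \emph{Proper CAT(0) actions of unipotent-free linear groups}, arXiv:2107.09490.

\bibitem[DT26]{DT}
S.~Douba and K.~Tsouvalas, \emph{Matrix entries, unipotents, and linearity of amalgams}, arXiv:2603.23969.

\bibitem[Gol84]{Goldman}
W.~M.~Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984), 200--225.

\bibitem[JM87]{JM}
D.~Johnson and J.~J.~Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, Discrete Groups in Geometry and Analysis, Birkh\"auser, 1987, 48--106.

\bibitem[Liu13]{Liu}
Y.~Liu, \emph{Virtual cubulation of nonpositively curved graph manifolds}, J. Topol. \textbf{6} (2013), 793--822.

\bibitem[MFP12]{MFP1}
P.~Menal-Ferrer and J.~Porti, \emph{Twisted cohomology for hyperbolic three manifolds}, Osaka J. Math. \textbf{49} (2012), 741--769; arXiv:1001.2242.

\bibitem[MFP14]{MFP2}
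P.~Menal-Ferrer and J.~Porti, \emph{Higher-dimensional Reidemeister torsion invariants for cusped hyperbolic 3-manifolds}, J. Topol. \textbf{7} (2014), 69--119; arXiv:1110.3718.

\bibitem[Pre26a]{SeifertUniform}
\emph{A uniform bound for the real linear dimension of Seifert manifold groups}, preprint 2612.33821 (2026).

\bibitem[Pre26b]{GraphUniform}
\emph{Uniform linearity of graph manifold groups}, Hexagon preprint 2612.04159v1 (2026), as cited in \cite{SeifertUniform}.

\bibitem[PW18]{PW}
P.~Przytycki and D.~T.~Wise, \emph{Mixed 3-manifolds are virtually special}, J. Amer. Math. Soc. \textbf{31} (2018), 319--347.

\bibitem[Sco73]{Scott}
G.~P.~Scott, \emph{Compact submanifolds of 3-manifolds}, J. London Math. Soc. (2) \textbf{7} (1973), 246--250.

\bibitem[Sha79]{Shalen}
P.~B.~Shalen, \emph{Linear representations of certain amalgamated products}, J. Pure Appl. Algebra \textbf{15} (1979), 187--197.

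\bibitem[Shi63]{Shimizu}
H.~Shimizu, \emph{On discontinuous groups operating on the product of the upper half planes}, Ann. of Math. (2) \textbf{77} (1963), 33--71.

\bibitem[Weh73]{Wehrfritz}
B.~A.~F.~Wehrfritz, \emph{Infinite Linear Groups}, Springer, 1973.

\bibitem[Wei64]{Weil}
A.~Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. (2) \textbf{80} (1964), 149--157.

\bibitem[Wis26]{Wise}
D.~T.~Wise, \emph{Linearity of graph-manifold groups}, arXiv:2610.13801.

\bibitem[WY26]{WuYe}
X.~Wu and S.~Ye, \emph{3-manifold groups are linear}, arXiv:2610.17608.

\end{thebibliography}

\end{document}
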